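\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{proposition}[teo]{Proposition}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\GSp}{{\rm GSp}}
\newcommand{\Sh}{{\rm Sh}}
\newcommand{\Frob}{{\rm Frob}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\rb}{\bar{\rho}}
\newcommand{\pf}{\noindent{\bf Proof}: }
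\newcommand{\qed}{\hfill\rule{2mm}{2mm}\medskip}

\begin{document}
\title{{\bf Serre's modularity conjecture for $\GL_n$ and reciprocity in characteristic zero}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n\geq 8$ be even and let $p$ be large. We prove that the Fontaine-Mazur-Langlands conjecture for self-dual $p$-adic representations implies Serre's conjecture for odd $n$-dimensional mod $p$ representations $\rb$ of $G_\Q$ that have large image and are generically triangular at $p$. These $\rb$ are not self-dual, and they are not assumed to lift to characteristic zero. The implication follows from a converse to Scholze's construction of Galois representations, which does not assume that conjecture: if $\rb\oplus\rb^\vee$ is the reduction of a suitable ordinary cusp form, then $\rb$ occurs in the mod $p$ cohomology of $\GL_n$. The main tool is the Galois action on the cohomology of Siegel modular varieties.
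\end{abstract}

\section{Introduction}

Let $n\geq 8$ be an even integer, let $p$ be a prime larger than a constant depending only on $n$, and let $\rb:G_\Q\to\GL_n(\bar\F_p)$ be a continuous irreducible representation. Assume that $\rb$ is odd, i.e., that complex conjugation has trace $0$. We call $\rb$ {\it modular} if it is attached, as in [Sch], to a Hecke eigenclass in
$$H^*\big(\GL_n(\Q)\backslash\GL_n(\A)/K\,\mathbb{R}_{>0}\SO(n),\ \bar\F_p\big)$$
for some level $K$. This property is unchanged by twisting and by duality. The generalization of Serre's conjecture [Se] due to Ash, Sinnott, Doud and Pollack predicts that $\rb$ is always modular (cf. [AS], [ADP], [He]). We will consider representations such that:

\medskip\noindent
(a) $\SL_n(k')\subset\rb(G_\Q)\subset\bar\F_p^\times\GL_n(k')$ for some finite field $k'$;\\
(b) the restriction of $\rb$ to the decomposition group $G_p$ is upper triangular, and its diagonal characters $\chi_1,\dots,\chi_n$ satisfy $\chi_i/\chi_j\neq 1,\omega$ for $i\neq j$, where $\omega$ is the mod $p$ cyclotomic character.
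\medskip

The proofs of the two-dimensional conjecture (cf. [KW], [Di]) begin by lifting $\rb$ to a geometric $p$-adic representation. So does Ramakrishna's earlier deduction of many cases of it from the conjecture of Fontaine and Mazur (cf. [Ra]). For our $\rb$ this first step is not available. The relevant deformation problem has negative expected dimension, and the eigenclass is expected in general to be a torsion class (cf. [CM], [CG]). Qian [Qi] has proved that $\rb$ becomes automorphic over some CM field, but this gives no class over $\Q$.

We will show that the conjecture can nevertheless be reduced to a statement in characteristic zero (Theorem \ref{teo:main}):

\medskip\noindent
{\it For every odd $\rb$ satisfying (a) and (b) there is an odd, finitely ramified representation $r:G_\Q\to\SO_{2n}(\bar\Q_p)$ with Zariski dense image, crystalline and ordinary at $p$ with distinct Hodge-Tate weights, such that if $r$ is automorphic then $\rb$ is modular.}
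\medskip

After a twist of $\rb$, the reduction of $r$ is $\rb\oplus\rb^\vee$. Scholze attaches a Galois representation to a torsion class for $\GL_n$ by placing the class in the boundary of the Siegel variety of genus $n$, and finding a cusp form congruent to it. Our task is to go in the opposite direction, from the cusp form to the boundary (Theorem \ref{teo:converse}). Suppose that the boundary contributes nothing. Then the patched cohomology of the Siegel variety is a Cohen-Macaulay module, and we get a contradiction from three facts:

\medskip\noindent
- The deformation ring of $\rb\oplus1\oplus\rb^\vee$ is graded, and the spin action of $G_\Q$ cuts the cohomology into $n+1$ consecutive pieces of a graded module.\\
- With well-chosen Taylor-Wiles primes, the support of the cohomology contains a reducible point where the deformation ring is as simple as possible.\\
- At such a point, that many consecutive pieces cannot all be Cohen-Macaulay.
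\medskip

Several ideas come from earlier work. The third fact is a form of the results of Stanley and Van den Bergh on modules of covariants (cf. [St], [VdB]). The first is suggested by the conjectures in [Zh], and its proof adapts an argument of Nekov\'a\v{r} [Ne]. The second needs a lifting theorem for a reducible residual representation. For such theorems in dimension two see Skinner-Wiles [SW], Thorne [Th] and Dotto-Thorne [DT]; the last paper also patches without killing the dual Selmer group. Our way of controlling that group by twisting is in the spirit of Mazur and Rubin [MR].

\medskip
Remark: We do not prove Serre's conjecture for $\GL_n$ itself, because we do not prove that $r$ is automorphic. We say nothing about the optimal weight and level. Like Scholze's theorem over $\Q$, our results use Arthur's classification [Ar] for $\Sp_{2n}$, and so depend on the results on which that work rests.

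\section{Preliminary results}

We write $n=2u$, and $\epsilon$ for the $p$-adic cyclotomic character. Our coefficient ring is a finite extension $\cO$ of $\Z_p$, with uniformizer $\varpi$ and residue field $k$, which we enlarge when necessary. A $p$-adic representation is called automorphic if it is attached to a regular algebraic cuspidal representation of a general linear group.

Let $\SO_{2n+1}$ act on $W=W_1\oplus W_0\oplus W_{-1}$, with $W_{\pm1}$ isotropic of rank $n$, and let $\lambda(t)$ act by $t^j$ on $W_j$. The centralizer of $\lambda$ is $\GL_n$, and we put $\bar r=\rb\oplus1\oplus\rb^\vee$. The Lie algebra is graded by $\lambda$:
$$\g=\textstyle\bigoplus_{j=-2}^{2}\g_j,\qquad \g_0={\rm ad}\,\rb,\quad \g_1=\rb,\quad\g_2=\Lambda^2\rb,\quad\g_{-j}=\g_j^\vee .$$
We regard $\SO_{2n}$ as the subgroup of $\SO_{2n+1}$ fixing $W_0$.

\medskip
$\bullet$ A preliminary twist:
\medskip

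Consider the following further conditions.

\medskip\noindent
(c) There are $g_0,g_1\in G_\Q$ such that $\rb(g_0)$ is a scalar of order $>2n$, $\omega(g_0)=1$, $\rb(g_1)=1$ and $\omega(g_1)\neq1$.\\
(d) If $\ell=p$ or $\rb$ ramifies at $\ell$, then no constituent of $\rb|_{G_\ell}$ or of $(\rb\otimes\rb)|_{G_\ell}$ is $1$ or $\omega^{\pm1}$.

\begin{lemma}\label{lem:twist}
If $\rb$ satisfies (a), then some twist of it satisfies (c) and (d).
\end{lemma}

\pf Take $k$ so large that the image lies in $k^\times\GL_n(k')$. Twist by a character that maps the inertia group at a new prime $\ell_1$ onto $k^\times$. The field $\Q(\rb)\cap\Q(\zeta_p)$ is abelian and unramified at $\ell_1$. So its Galois group is now a subquotient of ${\rm PGL}_n(k')/{\rm PSL}_n(k')$, of order at most $n<p-1$. This gives $g_1$.

Let $t>2n$ be a prime not dividing $p(p-1)\,\#\rb(G_\Q)$. By the Grunwald-Wang theorem there is a character of order $t$ that is non-trivial on $G_\ell$ for $\ell=p$ and for all ramified $\ell$. Twist by it, and replace $g_1$ by $g_1^t$. Now each $G_\ell$ in (d) contains an element on which $\omega$ is trivial and $\rb$ is a scalar of order $t$. This gives (d) and $g_0$. \qed

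From now on we assume (a)--(d). Let $S$ consist of $p$, the ramified primes, and one more prime whose Frobenius in $\Q(\rb,\zeta_p)$ is $g_0$. Then (d) holds at all $\ell\in S$.

\medskip
$\bullet$ Balanced lifts:
\medskip

Fix $J\subset\{1,\dots,n\}$ with $\#J=u$ and $\sum_{i\in J}(n-i)=u^2-u+2$. It exists because these sums take every value from $\binom u2$ to $\binom u2+u^2$. Define $\bar\psi_1,\dots,\bar\psi_n$ by placing $\chi_1,\dots,\chi_u$, in this order, at the positions in $J$, and $\chi_n^{-1},\dots,\chi_{u+1}^{-1}$ at the other positions. The characters
$$\bar\psi_1,\dots,\bar\psi_n,\ 1,\ \bar\psi_n^{-1},\dots,\bar\psi_1^{-1}$$
are distinct, and $\bar r|_{G_p}$ preserves a unique flag with these graded pieces. The flag is self-dual and stable under $\lambda$. Let $\n$ be the nilradical of its Borel subalgebra.

We call a representation {\it balanced of weight $h=(h_1>\dots>h_n>0)$} if on $G_p$ it is crystalline and upper triangular, and its $i$-th diagonal character is an unramified twist of $\epsilon^{h_i}$ lifting $\bar\psi_i$, for $i\leq n$. We fix a weight $h$ with $\bar\psi_i=\omega^{h_i}$ on inertia, such that the numbers $h_1,\dots,h_n,0$ differ by at least $2$, and such that the $h_i$ satisfy no non-trivial linear relation with integer coefficients bounded by a large constant depending on $n$.

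By (b) and (d), no root takes the value $1$ or $\omega$ on the diagonal characters. So, as in [CHT, 2.4.2], the triangular lifts with inertial characters $\epsilon^{h_i}$ form a liftable deformation condition. Its tangent space $L_p$ has dimension $h^0(G_p,\g)+\dim\n$, and for $j\neq0$ its part in $\g_j$ is $H^1(G_p,\g_j\cap\n)$. Its points in characteristic zero are crystalline, because of the gaps in $h$. The crystalline lifting ring of weight $h$ has regular generic fibre of the same dimension (cf. [BG]), so the balanced lifts form a connected component of that generic fibre.

Let $c$ be a complex conjugation and put $d_j=\dim(\g_j\cap\n)-\dim\g_j^{c}$. We have $\dim(\g_2\cap\n)=\sum_{i\in J}(n-i)$ and $\dim\g_{\pm2}^c=u^2-u$. Counting in the same way for the other $j$ gives
\begin{equation}\label{eq:d}
d_{\pm1}=0,\qquad d_2=2,\qquad d_{-2}=u-2\geq2,\qquad d_0=-u .
\end{equation}

\begin{lemma}\label{lem:mon}
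Let $r:G_\Q\to\S O_{2n+1}(\bar\Q_p)$ be semisimple, with reduction $\bar r$, pure of weight $0$, and with Hodge-Tate weights $0,\pm h_i$. Then the Zariski closure of its image is $\SO_{2n+1}$ or a conjugate of $\SO_{2n}$.
\end{lemma}

\pf By Sen's theorem, the identity component $H^0$ of the closure contains the Hodge-Tate cocharacter. So $W$ is a sum of distinct irreducible $H^0$-modules. The group $G_\Q$ permutes them through a group of order prime to $p$. Hence the reduction of each is a sum of some of $\rb,1,\rb^\vee$, which are non-isomorphic irreducible modules for $\SL_n(k')$. In particular each of these summands is stable under $G_\Q$.

If $\rb$ and $\rb^\vee$ occurred in different summands, these would be dual to each other and of dimension $n$. The determinant of one of them would have Hodge-Tate weight $\sum\pm h_i\neq0$, contradicting purity. So $H^0$ is an irreducible subgroup of $\SO_{2n}$ or $\SO_{2n+1}$. The proper connected irreducible subgroups are semisimple of rank $<n$, and they form finitely many conjugacy classes. They are excluded by the choice of $h$. Finally, the quadratic character on a stable line is trivial, since its reduction is. \qed

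$\bullet$ Graded deformation rings:
\medskip

Since $\lambda$ centralizes $\bar r$, the group $\Gm$ acts on the universal lifting ring of $\bar r$, for each choice of ramification and local conditions that we will make. Choose, once and for all, matrix entries of the images of finitely many elements of $G_\Q$ whose differentials are coordinates on the space of coboundaries. Set each of them equal to the Teichm\"uller lift of its residual value. We call the resulting quotient $R$ the {\it graded deformation ring}. Its tangent space is the Selmer group, and every lift is conjugate to a specialization of the lift over $R$.

We have $R=\prod_jR_j$, where the coordinates of classes in $\g_j$ have weight $j$. The ring $R_0$ is complete, local and Noetherian, and $\bigoplus R_j$ is a finitely generated $R_0$-algebra with completion $R$. The map $\Spec R\to\Spec R_0$ is surjective, and it preserves intersections of closed $\Gm$-stable subsets. The {\it fixed locus} is defined by the $R_j$ with $j\neq0$. It is closed in both spectra, and it parametrizes deformations of $\rb$. If $R$ is a domain with non-zero elements of positive and of negative weight, then $\bigoplus R_j$ has transcendence degree one over $R_0$, and the dimension formula gives
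\begin{equation}\label{eq:dim}
\dim R_0=\dim R-1 .
\end{equation}

Let $V=\bigoplus_{i=0}^nV_i$, with $V_i=\Lambda^iW_1$, be the spin module. For $g\in\SO_{2n+1}$ let $s(g)\in\GL(V)$ be the square of either lift of $g$ to the spin group. This is a morphism of schemes, and on $\GL_n$ it is $s(g)=\bigoplus\det(g)^{-1}\Lambda^i(g^2)$. If $r$ is the lift over $R$, then $s(r(g))$ belongs to the algebra
$$\cA=\bigoplus_{0\leq i,j\leq n}\Hom(V_i,V_j)\otimes R_{j-i}.$$

\begin{lemma}\label{lem:gen}
(i) $R_0$ is topologically generated by the traces of $r$.\\
(ii) $\cA$ is topologically generated by $R_0$ and the elements $s(r(g))$.
\end{lemma}

\pf We filter everything by the powers of the maximal ideal of $R$, and check generation on the associated graded algebras. Choose homogeneous generators $x$ of $R$, dual to a basis of Selmer classes $c_x$.

The modules $\g_j$, for $j\neq0$, are absolutely irreducible and pairwise non-isomorphic. Moreover $H^1(\bar r(G_\Q),\g_j)=0$, since $\bar r(g_0)$ is central and acts by a non-trivial scalar. Let $x$ run through the generators of non-zero weight $j(x)$. Then the vectors $(c_x(g))_x$, for $g\in\ker\bar r$, span $\bigoplus_x\g_{j(x)}$: a proper span would be a submodule, and would give a linear relation among the $c_x$.

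(i) The elements $\bar r(g)$ span $\bigoplus\End(W_i\otimes k)$. Multiply the elements $r(g)-1$, for $g\in\ker\bar r$, on both sides by elements of the group algebra. We obtain as leading terms all of $\Hom(W_i,W_{i+j(x)})\otimes x$, for each generator $x$ of non-zero weight. A minimal monomial of weight zero in these generators has factors of weights $(1,-1)$, $(2,-2)$, $(1,1,-2)$ or $(-1,-1,2)$. Each of these is a cycle through the indices $1,0,-1$, so the monomial is the leading term of the trace of a product. The generators of weight zero are leading terms of traces too, since a first order deformation of $\rb$ is determined by its trace. This proves (i).

(ii) The $V_i\otimes k$ are absolutely irreducible for $\SL_n(k')$, which is generated by squares, and $s(\bar r(g_0))$ acts on them by distinct scalars. So the $s(\bar r(g))$ generate $\bigoplus\End(V_i\otimes k)$. For $j\neq0$ the map $\g_j\to\Hom(V_i,V_{i+j})\otimes k$ is non-zero whenever $0\leq i,i+j\leq n$. As before, we obtain all of $\Hom(V_i,V_{i+j(x)})\otimes x$ as leading terms.

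Finally, the factors of a monomial of weight $j-i$ can be ordered so that the path from $i$ to $j$ stays in $[0,n]$. Indeed the steps have length at most $2$, so while factors of both signs remain one of them can be used. Thus these leading terms generate the associated graded algebra of $\cA$. \qed

$\bullet$ Patching:
\medskip

By the {\it limit} of a sequence of complete local rings, or of modules over them, with boundedly many generators, we mean the usual Taylor-Wiles construction. We pass to a subsequence along which the quotients by each power of the maximal ideal are eventually isomorphic, compatibly with all the maps and gradings under consideration, and we take the inverse limit. Limits carry the index $\infty$.

\section{Siegel varieties without boundary cohomology}

We will use the following known results.

\medskip\noindent
(A) (Arthur [Ar]; see [BLGGT, 2.1], [Ca] and [KS] for the Galois representations.) Let $\sigma$ be a cuspidal representation of $\Sp_{2n}(\A)$, unramified at $p$, with infinitesimal character $h$. Because of the gaps in $h$, its parameter is a sum of self-dual cuspidal representations. It has a semisimple Galois representation $r_\sigma$ with values in $\SO_{2n+1}$, which is pure of weight $0$ and crystalline with weights $0,\pm h_i$. For $\ell\neq p$, the component $\sigma_\ell$ lies in the tempered packet of $r_\sigma|_{G_\ell}$.

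Conversely, if $r:G_\Q\to\SO_{2n}(\bar\Q_p)$ is odd, automorphic and crystalline with weights $\pm h_i$, then $r\oplus1=r_\sigma$ for such a $\sigma$, with $\sigma_\infty$ in the discrete series. For this parameter the multiplicity formula imposes one sign condition. So a given finite part occurs with at most $2^{n-1}$ of the $2^n$ discrete series, each with multiplicity one.

\medskip\noindent
(B) (The congruence relation; [FC, VII], [We].) At a good prime, Frobenius acting on the \'etale cohomology of a Siegel variety is annihilated by the spin Hecke polynomial.

\medskip\noindent
(C) (Yang-Zhu, the main theorem of [YZ].) Let $\Sh_K$ be the Siegel variety of genus $n$ and neat level $K$, of dimension $d$, and let $p>2n$. Let $\ell\nmid 2p$ be a prime where $K$ is hyperspecial, and let $\xi$ be a mod $p$ Satake parameter at $\ell$ on which no root takes the value $\ell$. Then $H^i(\Sh_K,\bar\F_p)_\xi=0$ for $i<d$, and $H^i_c(\Sh_K,\bar\F_p)_\xi=0$ for $i>d$.
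\medskip

A {\it Taylor-Wiles prime of level $N$} is a prime $q\notin S$, with $q\equiv1\pmod{p^N}$, such that $\bar r(\Frob_q)$ has distinct eigenvalues. Every lift of $\bar r|_{G_q}$ is then a sum of tame characters.

Fix a neat level $K\subset\GSp_{2n}(\hat\Z)$ which is hyperspecial at $p$ and outside $S$. For a set $Q$ of Taylor-Wiles primes, let $K_0(Q)\subset K$ be the subgroup that is Iwahori at $Q$. Let $\Delta_Q$ be the $p$-part of $\prod_{q\in Q}(T/Z)(\F_q)$, where $T$ is the diagonal torus and $Z$ is the centre. Let $K_1(Q)$ be the kernel of $K_0(Q)\to\Delta_Q$. Let $\mathcal{V}$ be an integral local system with infinitesimal character $h$, and let $\m$ be the maximal ideal attached to $\bar r$ in the unramified Hecke algebra of $\Sp_{2n}$. Put
$$M_Q=H^d(\Sh_{K_1(Q)},\mathcal{V})_\m .$$
Let $R_Q^{\rm cr}$ be the graded deformation ring of lifts that are unramified outside $S\cup Q$ and crystalline of weight $h$ at $p$, and let $\cA_Q$ be the corresponding algebra.

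\begin{lemma}\label{lem:free}
Suppose that $\rb$ is not modular. Then $M_Q$ equals the corresponding cohomology with compact support. It is free over $\cO[\Delta_Q]$, of rank bounded in terms of $K$ and $\#Q$.
\end{lemma}

\pf Suppose that $\m$ occurs in the mod $p$ cohomology of the Borel-Serre boundary at some level. By the stratification of the boundary and Hochschild-Serre, it comes through the Satake transform from the mod $p$ cohomology, at some level, of a proper Levi subgroup $\prod\GL_{n_i}\times\Sp_{2m}$. Each factor has a Galois representation by [Sch]. Hence
$$\bar r\cong\bar\sigma\oplus\bigoplus_i(\rb_i\oplus\rb_i^\vee),$$
where each $\rb_i$ is modular. The only possibility is that there is a single $\rb_i$, isomorphic to $\rb$ or $\rb^\vee$. This contradicts our hypothesis.

So $H^*_{c,\m}=H^*_\m$ at all levels. We apply (C) at a large prime whose Frobenius in $\Q(\rb,\zeta_p)$ is $g_1$, and find that the localized mod $p$ cohomology lies in degree $d$. The same is true with coefficients in $\mathcal{V}/\varpi$. Indeed, the vanishing for the boundary and in degrees $<d$ follows from Hochschild-Serre for a covering that trivializes $\mathcal{V}/\varpi$, and the vanishing in degrees $>d$ follows by duality.

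Thus $R\Gamma(\Sh_{K_1(Q)},\mathcal{V})_\m$ is a perfect complex of $\cO[\Delta_Q]$-modules whose residual cohomology lies in one degree. So $M_Q$ is free, and its rank is computed at level $K_0(Q)$. The cohomology is cuspidal, since the weight is regular. By (A), a representation contributing at level $K_0(Q)$ is an irreducible unramified principal series at each $q\in Q$. So each $q$ multiplies the rank by the order of the Weyl group. \qed

\begin{proposition}\label{prop:spin}
Suppose that $\rb$ is not modular. Then $M_Q$ is a continuous $\cA_Q$-module, on which the traces of Frobenius elements act as Hecke operators.
\end{proposition}

\pf Write $M_Q\otimes\bar\Q_p=\bigoplus\pi_f^{K_1(Q)}\otimes H_\pi$, where $\pi$ runs through cuspidal representations of $\GSp_{2n}$ and $G_\Q$ acts on $H=H_\pi$. Let $r_\pi$ be attached by (A) to the restriction of $\pi$ to $\Sp_{2n}$.

The roots of the spin Hecke polynomial have the form $b\prod_{i\in I}a_i$, where $1,a_i^{\pm1}$ are the eigenvalues of $r_\pi(\Frob)$. The product $b^2\prod a_i$ is the value at Frobenius of a character $\nu$, a Tate twist of the central character. By (B) and Chebotarev, for every $g\in G_\Q$,
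\begin{equation}\label{eq:es}
\nu(g)^{-1}H(g)^2\ \text{ is killed by the characteristic polynomial of }\ s(r_\pi(g)).
\end{equation}
We claim that $H$, with the operators $\nu(g)^{-1}H(g)^2$, is a direct summand of a sum of copies of $V$, with the operators $s(r_\pi(g))$.

Let $\Gamma$ be the Zariski closure of the image of $(H,r_\pi,\nu)$, so that (\ref{eq:es}) holds on $\Gamma$. By Lemma \ref{lem:mon}, $\Gamma$ maps onto $\SO_m$, where $m=2n$ or $2n+1$. Choose a lift ${\rm Spin}_m\to\Gamma$, and a maximal torus $T'$ of ${\rm Spin}_m$. By (\ref{eq:es}), the weights of $T'$ on $H$ are spin weights. So $H$ is a sum of spin or half-spin modules.

Let $U$ be the unipotent radical of $\Gamma$. Suppose that $v\in U$ commutes with $T'$, and let $t\in T'$ be generic. Then $H(tv)^2$ is killed by a separable polynomial, so $v=1$. Thus $0$ is not a weight of ${\rm Lie}\,U\subset\End H$. If $m$ is odd, ${\rm Lie}\,U$ is a representation of the adjoint group $\SO_m$, and it follows that $U=1$.

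If $m$ is even, it follows that $U$ lies in $[\Gamma,\Gamma]$. This group is the closure of the image of $G_{\Q^{\rm ab}}$, and it also contains the image of ${\rm Spin}_m$. The connected Siegel varieties, with their action of $\Sp_{2n}(\A_f)$, are defined over $\Q^{\rm ab}$. So by the multiplicity statement in (A), $H$ embeds in a sum of $[\Gamma,\Gamma]$-modules of dimension at most $2^{n-1}$. These are irreducible already for ${\rm Spin}_m$, and again $U=1$.

Let $\Gamma'$ be the kernel of $\Gamma\to\SO_m$. For $\gamma\in\Gamma'$, the operator $\nu(\gamma)^{-1}H(\gamma)^2$ is unipotent by (\ref{eq:es}). Since $\Gamma'$ is reductive, its identity component is therefore a torus acting by scalars. So all elements of $\Gamma'$ are semisimple, and $H(\gamma)^2=\nu(\gamma)$ on $\Gamma'$. The connected perfect group ${\rm Spin}_m$ centralizes $\Gamma'$, and together they generate $\Gamma$. The claim follows.

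After a ramified extension of coefficients, $r_\pi$ is conjugate to an integral representation with semisimple reduction. So it defines a point of $R^{\rm cr}_Q$. At this point $\cA_Q$ acts on $V$. By the claim and Lemma \ref{lem:gen} it then acts on $H_\pi$, and so on $M_Q\otimes\bar\Q_p$. The traces of Frobenius elements act as Hecke operators, and $s(r(g))$ acts as $\nu(g)^{-1}g^2$, where $\nu(g)$ is a unit in the algebra of central Hecke operators. These operators preserve the lattice $M_Q$. By Lemma \ref{lem:gen} and Chebotarev, so does all of $\cA_Q$. \qed

\subsection{Road map of the proof}

We suppose that $\rb$ is not modular, and that $\rb\oplus\rb^\vee$ has an automorphic balanced lift.

In section 4 we choose Taylor-Wiles primes. They cannot kill the dual Selmer groups of the modules $\g_j$ with $j\neq0$, but they can make the corresponding relations generic. This forces the patched deformation ring to be irreducible.

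In section 5 we deduce that all the balanced lifts of weight $h$ with values in $\SO_{2n}$ are automorphic.

In section 6 we use these lifts to put the whole patched deformation space of $\rb$ in the support of the limit of the modules $M_Q$. At its generic point, Lemma \ref{lem:free} and Proposition \ref{prop:spin} contradict each other.

\section{Generic relations: the twisting trick}

We need the result of this section in two settings. In the first, $F=E=\Q$ and the group is $\SO_{2n+1}$ or $\SO_{2n}$.

In the second, $E$ is a CM field linearly disjoint from $\Q(\rb,\zeta_p)$, with totally real subfield $F$ and quadratic character $\delta$. The group is $\mathcal{G}=\GL_{2n}\rtimes\Gal(E/F)$, where the involution fixes ${\rm O}_{2n}$, and the residual homomorphism is $(\rb\oplus\rb^\vee,\delta)$. Its Lie algebra has the graded pieces
$$\g_0={\rm ad}\,\rb\oplus({\rm ad}\,\rb\otimes\delta),\qquad\g_2=\Lambda^2\rb\oplus(\Sym^2\rb\otimes\delta),\qquad\g_{-2}=\g_2^\vee .$$
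Graded deformation rings are defined as before. Lemma \ref{lem:gen}(i) holds for traces on $G_E$, with the same proof, if each class $c_x$ is taken in an irreducible summand.

In both settings let $S_F$ be a finite set of places, containing those above $p$ and $\infty$ and the ramified ones. Let $\Sigma\subset S_F$ be a set of finite places not dividing $p$. At the places of $S_F\setminus\Sigma$ we impose liftable $\Gm$-stable conditions, whose tangent spaces $L_v$ are compatible with the decomposition of each $\g_j$, $j\neq0$, into irreducible summands. At each $v\in\Sigma$ we are given a conjugation-invariant quotient of the lifting ring, and $R_\Sigma$ denotes the completed tensor product of these quotients. Let $R_Q$ be the graded deformation ring with ramification also allowed at $Q$. Let $R_Q^+$ be the power series ring over it obtained by adding a frame at each $v\in\Sigma$. It is a graded $R_\Sigma$-algebra.

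The letter $U$ will run through the irreducible summands of the $\g_j$, $j\neq0$. Let $H(U)$ be the Selmer group defined by the $L_v$, with the zero condition at $\Sigma$. Let $H^\perp(U)\subset H^1(F,U^\vee(1))$ be its dual Selmer group, and put
$$e(U)=\dim H(U)-\dim H^\perp(U).$$
Taylor-Wiles places are required to split in $E$. At such a place $H^*(G_v,U)=0$, so ramification at $Q$ does not change these groups.

\begin{proposition}\label{prop:twist}
For each $N\geq4$ there is a set $Q_N$ of Taylor-Wiles places of level $N$, of cardinality independent of $N$, with the following properties.

\smallskip\noindent
(i) The map $H^1(G_{F,S_F},\g_0(1))\to\bigoplus_{v\in Q_N}H^1(G_v,\g_0(1))$ is injective.

\smallskip\noindent
(ii) There is a graded surjection $\cR_N=R_\Sigma[[z]]/(f)\to R^+_{Q_N}$. It is an isomorphism modulo the $N$-th power of the maximal ideal, and its kernel is generated by elements of weight zero. The relations $f$ have non-zero weight, and there are $\sum\dim H^\perp(U)$ of them. For suitable positive degrees on the variables $z$, the initial forms of the $f$ modulo the maximal ideal of $R_\Sigma$ are the entries of vectors
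$$T_U\,x_U .$$
Here $x_U$ is the column of coordinates on $H(U)$, the matrix $T_U$ has $\dim H^\perp(U)$ rows, and the entries of all the $T_U$ are independent linear forms of weight zero.

\smallskip\noindent
(iii) Suppose that $e(U)\geq1$ for all $U$, and let $\cR$ be $\cR_N$ or the limit $R^+_\infty$. Then $\cR$ is flat over $R_\Sigma$, and its closed fibre is a normal complete intersection on which all the $x_U$ are non-zero. The preimage in $\Spec\cR$ of an irreducible closed subset of $\Spec R_\Sigma$ is irreducible.
\end{proposition}

\pf Let $G'$ be the absolute Galois group of $E(\rb,\zeta_{p^N})$. The classes we consider, in $\g_0(1)$, in $U$ and in $U^\vee(1)$, restrict injectively to $G'$, by the central elements $g_0$ and $g_1$. Since $\SL_n(k')$ is perfect, there is an element $\sigma_0\in G_{E(\zeta_{p^N})}$ such that $\bar r(\sigma_0)$ has distinct eigenvalues, and we can take it trivial on any given finite solvable extension.

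Part (i) is the usual Taylor-Wiles argument. Every non-zero submodule of $\g_0(1)$ has non-zero coinvariants for $\sigma_0$. So a non-zero class is non-zero at a place with a suitable Frobenius in $G'\sigma_0$. We choose enough such places, and we now add some more.

For $c\in H(U)$ and $c'\in H^\perp(U)$, the class $c\cup c'\in H^2(F,k(1))$ is everywhere locally zero, hence zero. Fix cocycles representing bases of these groups, and for each pair fix a cochain $b$ with $db=c\cup c'$. Let $S^*\supset S_F$ be a finite set outside of which all these cochains are unramified. For $\sigma\in\sigma_0G'$ put
$$\beta_\sigma(c,c')=b(\sigma)-\big\langle(\sigma-1)^{-1}c(\sigma),\,c'(\sigma)\big\rangle .$$
This defines an element $\beta_\sigma$ of the space $\mathcal{B}=\bigoplus_U(H(U)\otimes H^\perp(U))^*$. If we multiply $\sigma_0$ by a commutator $[\gamma,\gamma']$ of elements of $G'$, then $c$ and $c'$ do not change, and $\beta$ changes by
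$$\langle c(\gamma'),c'(\gamma)\rangle-\langle c(\gamma),c'(\gamma')\rangle .$$
All the modules $U$ and $U^\vee(1)$ are pairwise non-isomorphic, by the existence of $g_1$. As in Lemma \ref{lem:gen}, the joint values on $G'$ of all our cocycles span the direct sum of their coefficient modules. By bilinearity, the changes just computed span $\mathcal{B}$.

Take $\sigma_0$ trivial on the abelian extension of $F(\zeta_p)$ cut out by $H^1(G_{F,S^*},\mu_p)$. The commutators are trivial on it as well. By Chebotarev there is a set $Q'$ of Taylor-Wiles places $v\notin S^*$, split in this extension, such that the $\beta_{\Frob_v}$ form a basis of $\mathcal{B}$. We add $Q'$ to $Q_N$. By Poitou-Tate duality, for each $v\in Q'$ there is a character
$$\theta_v:G_F\to\F_p$$
that is ramified exactly at $v$ and is trivial on the decomposition groups at $S^*$.

Now present $R^+_{Q_N}$ over $R_\Sigma$ with a minimal set of homogeneous variables $z$. We recall how the relations are controlled (cf. [CHT, 2.2--2.3]). The obstruction group has a subspace dual to the dual Selmer group, and the quotient embeds in $\bigoplus_{v\in Q_N}H^2(G_v,\g)$. By (i), the dual Selmer group is $\bigoplus H^\perp(U)$. Its basis elements $c'$ give the relations $f$. The remaining obstructions have weight zero. They vanish for rings whose maximal ideal has zero $N$-th power, because the local equations $(1+y)^{Nv-1}=1$ hold automatically there. This gives $\cR_N$.

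Among the basis vectors of the relative tangent space we take the classes $\theta_v\cdot d\lambda$, with coordinates $t_v$, and our classes $c$, with coordinates $x_c$. The quadratic terms of the relations are given by cup products. If $U\subset\g_j$, then $d\lambda$ acts on $U$ by $j$. So the coefficient of $t_vx_c$ in the relation attached to $c'$ is $j$ times the Poitou-Tate pairing of $\theta_v\cup c$ with $c'$. It is zero unless $c$ and $c'$ belong to the same $U$.

To compute the pairing, we trivialize $\theta_v\cup c\cup c'$ globally by $-\theta_v\cup b$. The local terms at $S^*$ vanish, because $\theta_v$ does. At $w\in Q_N$ write $c|_{G_w}=dm_w$, with $m_w=(\Frob_w-1)^{-1}c(\Frob_w)$. Up to sign, the local term is
$${\rm inv}_w\big(\theta_v\cup(b-m_w\cup c')\big).$$
The second factor is an unramified homomorphism with value $\beta_{\Frob_w}(c,c')$ at Frobenius. So the term is zero for $w\neq v$, and for $w=v$ it is a fixed non-zero multiple of $\beta_{\Frob_v}(c,c')$.

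Give the $t_v$ degree $1$, the $x_c$ degree $2$, and the other variables degree $3$. Modulo the maximal ideal of $R_\Sigma$, a relation $f$ has no linear term, and each of its monomials involves a variable of non-zero weight. So its monomials of degree at most $3$ are the $t_vx_c$. Since the $\beta_{\Frob_v}$ form a basis of $\mathcal{B}$, we get (ii).

For (iii), let $T$ be a generic matrix with $a$ rows and $a+e$ columns, where $a,e\geq1$. Stratifying by the rank of $T$, we see that the scheme $Tx=0$ is a complete intersection. It is smooth outside the locus where $x=0$ and $T$ has rank $<a$, which has codimension $2e+1$ in it. So it is geometrically normal, and the same is true of a product of such schemes with an affine space.

Hence the initial forms in (ii) are a regular sequence, and they define the associated graded ring of the closed fibre. So the closed fibre is geometrically normal, and the $f$ are a regular sequence in $k[[z]]$, which gives flatness. The same initial forms describe $R_\infty^+$.

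Finally, let $D$ be the normalization of an integral quotient of $R_\Sigma$. Then $D\to\cR\otimes_{R_\Sigma}D$ is a flat map of complete local rings with the same residue field, and its closed fibre is geometrically normal. So all its fibres are normal (cf. [EGA, 7.5]). Thus $\cR\otimes_{R_\Sigma}D$ is a normal local ring, hence a domain. \qed

\section{A lifting theorem}

\begin{proposition}\label{prop:lift}
Suppose that $\rb\oplus\rb^\vee$ is the semisimplified reduction of an automorphic representation $r_0:G_\Q\to\SO_{2n}(\bar\Q_p)$, balanced of some weight. Let $R$ be the graded deformation ring of lifts to $\SO_{2n}$ that are balanced of weight $h$ and unramified outside a given finite set. Then $R_0$ is finite over $\cO$, and each of its $\bar\Q_p$-points is the trace of an irreducible automorphic representation.
\end{proposition}

\pf Choose an imaginary quadratic field $E_0$, disjoint from $\Q(\rb,\zeta_p)$, in which $p$ splits. Choose an algebraic character $\mu$ of $G_{E_0}$, crystalline at $p$, with $\mu\mu^c=\epsilon^{1-2n}$. Call a prime $\ell\neq p$ bad if it lies in the given set, or if $r_0$, $E_0$ or $\mu$ ramifies at it. At a bad prime, the eigenvalues of inertia in any lift over a domain are roots of unity of bounded order.

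We can therefore choose a totally real solvable Galois extension $F/\Q$, such that $E=FE_0$ is linearly disjoint from $\Q(\rb,\zeta_p)$, the prime $p$ splits completely in $E$, and the following holds at each place $v$ in the set $\Sigma$ of places above the bad primes. The place $v$ splits in $E$, we have $Nv\equiv1\pmod p$, both $\rb$ and $\bar\mu$ are trivial at $v$, and $\mu$ and all lifts from $\Q$ are unipotently ramified at $v$. Then we compose $F$ with a cyclic extension of large prime degree, split at $p$ and inert at the bad primes, so that $[F:\Q]>4n^2\,\#\Sigma$.

We use the second setting of section 4. Twisting by $\mu$ identifies lifts to $\mathcal{G}$ with the conjugate self-dual lifts of [CHT]. At the places above $p$ we impose the triangular condition in $\GL_{2n}$ with inertial characters $\epsilon^{\pm h_i}$, in the balanced order. It is liftable. The numbers $\dim(U\cap\n)-\dim U^c$ for $U=\Sym^2\rb\otimes\delta$ and its dual are $2$ and $u-2$, just as for $\Lambda^2\rb$ and its dual. So the Greenberg-Wiles formula gives
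$$e(U)\geq2[F:\Q]-\#\Sigma\cdot\dim U\geq1 .$$

At $v\in\Sigma$ we use Taylor's two conditions: inertia has characteristic polynomial $(X-1)^{2n}$, or $\prod(X-\zeta_i)$ for fixed distinct tame characters $\zeta_i$ of order $p$. This gives rings $R^1_\Sigma$ and $R^\zeta_\Sigma$ with the same reduction modulo $\varpi$. By [Ta, section 3], both are equidimensional of dimension $1+4n^2\#\Sigma$, with generic points of characteristic zero. The second is irreducible. For the first, each component of the special fibre lies on a unique component.

Let $*$ be $1$ or $\zeta$, let $Q_N$ be given by Proposition \ref{prop:twist}, and put $q=\#Q_N$. Consider the definite unitary group in $2n$ variables for $E/F$ that is quasi-split at all finite places. Let $M_N^*$ be its space of ordinary algebraic modular forms (cf. [Ge]) of the weight given by $h$ and $\mu$. The level at $\Sigma$ is Iwahori with character $*$, and the level at $Q_N$ is the kernel of the map from the Iwahori subgroup to the $p$-part $\Delta_N$ of its torus. We localize at the residual representation, and at the eigenvalues of the operators at $p$ that give the balanced order. The stabilizers have order prime to $p$, since $[E(\zeta_p):E]>2n$. So $M^*_N$ is free over $\cO[\Delta_N]$, of bounded rank, and $M_N^1/\varpi=M_N^\zeta/\varpi$. These spaces are non-zero, by solvable base change applied to $r_0$, descent to the unitary group, and the independence of the weight for ordinary forms (cf. [Ge]).

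Each eigenform in $M_N^*$ has a Galois representation that extends to $\mathcal{G}$ after twisting by $\mu^{-1}$ (cf. [BC]). Over a ramified extension it has a model with semisimple reduction. By local-global compatibility it gives a point of $R^*_{Q_N}$. So, by Lemma \ref{lem:gen}(i), $M_N^*$ is a module over $R^*_{Q_N,0}$. The diamond operators are roots of the characteristic polynomials of inertia, so they are integral of bounded degree over this ring. Therefore the limit $M^*_\infty$ is a finite Cohen-Macaulay $R^*_{\infty,0}$-module, of dimension $1+2nq$.

Let $Z\subset\Spec R^*_\Sigma$ be closed and stable under conjugation. Its preimage in $\Spec R^{*,+}_\infty$ comes from a $\Gm$-stable closed subset of $\Spec R^*_\infty$. Let $Y(Z)$ be the image of that subset in $\Spec R^*_{\infty,0}$. The operation $Y$ preserves unions and intersections. We have $h^0(F,\g)=1$ and $h^0(F,\g(1))=0$, and the local terms at $p$ and $\infty$ cancel. So, by Greenberg-Wiles, the closed fibre in Proposition \ref{prop:twist}(iii) has dimension $1+2nq$. If $Z$ is irreducible, that proposition and (\ref{eq:dim}) show that $Y(Z)$ is irreducible, and that
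\begin{equation}\label{eq:Y}
\dim Y(Z)=\dim Z-4n^2\#\Sigma+2nq .
\end{equation}
So the components of $\Spec R^*_{\infty,0}$ are the sets $Y(D)$, where $D$ runs through the components of $\Spec R^*_\Sigma$. They have dimension $1+2nq$, and the support of $M^*_\infty$ is a union of some of them.

We can now follow Taylor. The module $M_\infty^\zeta$ has full support, by irreducibility. Hence $M^1_\infty/\varpi$ is supported on the whole special fibre. Let $D$ be a component of $\Spec R^1_\Sigma$, and let $\bar D$ be a component of its special fibre. For $D'\neq D$, formula (\ref{eq:Y}) shows that $Y(\bar D)\cap Y(D')=Y(\bar D\cap D')$ has smaller dimension than $Y(\bar D)$. So $Y(D)$ must be in the support, and $M^1_\infty$ has full support.

At a point of $R^1_{\emptyset,0}$ the diamond operators are unipotent. So the point lies in the support of the coinvariants of $M_\infty^1$, which are the limit of the spaces of Iwahori level at $Q_N$. As in Lemma \ref{lem:free}, the eigenforms in those spaces are unramified at $Q_N$. They therefore belong to a fixed finite set. We conclude that $R^1_{\emptyset,0}$ is finite over $\cO$, and that its $\bar\Q_p$-points are automorphic over $E$. The base changes are cuspidal, because of the gaps in $h$ and because $\rb|_{G_E}$ is not conjugate self-dual.

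It remains to go back to $\Q$. Let $r$ be the lift over an integral quotient of $R/\varpi$. By the finiteness just proved, its traces on $G_E$ are constant. So the eigenvalues of every $r(g)$ lie in $\bar\F_p$, and all its traces are constant. By Lemma \ref{lem:gen}(i), $R_0/\varpi$ is Artinian. The semisimple representation attached to a $\bar\Q_p$-point of $R_0$ is automorphic over $E$, hence pure. By Lemma \ref{lem:mon} its image is Zariski dense in $\SO_{2n}$. So it is automorphic over $\Q$, by solvable descent (cf. [BLGGT, Lemma 2.2.2]). \qed

\section{Proof of the main theorems}

We begin with the commutative algebra.

\begin{lemma}\label{lem:koszul}
Let $A=\bigoplus A_j$ be a graded ring with $A_0$ Noetherian and local. Let $x_1,\dots,x_\alpha\in A_2$ and $y_1,\dots,y_\beta\in A_{-2}$, where $\alpha,\beta\geq2$ and $2\alpha+2\beta=n$. Suppose that the products $x_ay_b$ generate an ideal of definition $I$ of $A_0$. Let $M_0,\dots,M_n$ be finite $A_0$-modules, with associative products $A_j\otimes M_i\to M_{i+j}$ for $0\leq i,i+j\leq n$. If each non-zero $M_i$ has depth at least $\alpha+\beta-1$, then all the $M_i$ are zero.
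\end{lemma}

\pf For $2\alpha\leq i\leq n$, consider the graded piece of the Koszul complex on the $x_a$, placed in degrees $-\alpha,\dots,0$:
$$C:\quad 0\to M_{i-2\alpha}\to\dots\to M_{i-4}^{\binom\alpha2}\to M_{i-2}^{\alpha}\to M_i\to0 .$$
Multiplication by $x_ay_b$ on $C$ is homotopic to zero. The homotopy is $y_b$ times the exterior product with the $a$-th basis vector, and it only involves indices between $i-2\alpha$ and $i$. So the cohomology of $C$ is killed by $I$, and $C\simeq R\Gamma_I(C)$. By the depth hypothesis, the latter complex has cohomology only in degrees $\geq\beta-1\geq1$. Hence $C$ is exact, and
$$M_i=\sum_ax_aM_{i-2}\qquad(i\geq2\alpha).$$
In the same way $M_i=\sum_by_bM_{i+2}$ for $i\leq n-2\beta=2\alpha$. For $i=2\alpha-1$ and $i=2\alpha$, the two formulas give $M_i=IM_i$, so $M_i=0$. The same formulas then give the vanishing of the other $M_i$. \qed

\begin{teo}\label{teo:converse}
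Let $n\geq8$ be even, let $p$ be large in terms of $n$, and let $\rb:G_\Q\to\GL_n(\bar\F_p)$ be odd and satisfy (a)--(d). Suppose that $\rb\oplus\rb^\vee$ is the semisimplified reduction of a balanced automorphic representation $G_\Q\to\SO_{2n}(\bar\Q_p)$. Then $\rb$ is modular.
\end{teo}

\pf Suppose that it is not. For each set $Q$ of Taylor-Wiles primes we have graded quotients
$$R^{\rm cr}_Q\to R^{\rm bal}_Q\to R^{\rm min}_Q\to R^{\rm ev}_Q ,$$
defined as follows. In $R^{\rm bal}$ we impose the balanced condition at $p$. At $\ell\in S\setminus\{p\}$, condition (d) gives $H^*(G_\ell,\g_j)=0$ for $j\neq0$, so local deformations of $\bar r$ are the same as local deformations of $\rb$. In $R^{\rm min}$ we require these to be minimally ramified. This is a liftable condition with tangent space of dimension $h^0$ (cf. [CHT, 2.4.4]), and it is defined by equations of weight zero. In $R^{\rm ev}$ we kill the elements of odd weight, which means that we consider lifts to $\SO_{2n}$.

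Apply Proposition \ref{prop:twist} to $R^{\rm min}$, with $F=\Q$ and $\Sigma=\emptyset$, and put $q=\#Q_N$. Here $e(\g_j)=d_j$. Setting the variables of odd weight equal to zero, we get the presentation (ii) for $R^{\rm ev}$, and by (\ref{eq:d}) part (iii) applies to it. So the corresponding rings $\cR^{\rm ev}_N$ and $R_\infty^{\rm ev}$ are domains. By Greenberg-Wiles they have dimension $2+nq$. By (\ref{eq:dim}), their parts of weight zero are domains of dimension $1+nq$.

There are finitely many inertial types of minimally ramified lifts at $S\setminus\{p\}$. The corresponding packets meet finitely many Bernstein components. So we can fix the level $K$ of section 3 in such a way that all their members have fixed vectors.

By Lemma \ref{lem:free}, the limit $M_\infty$ of the $M_{Q_N}$ is finite and free over a power series ring in $nq$ variables over $\cO$. By Proposition \ref{prop:spin}, it is a module over the algebra $\cA_\infty$ of $R^{\rm cr}_\infty$. By (A), the diamond operators are roots of the characteristic polynomials of inertia. Therefore $M_\infty$ is a finite $R^{\rm cr}_{\infty,0}$-module, and it is zero or Cohen-Macaulay of dimension $1+nq$.

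\medskip
$\bullet$ The support of $M_\infty$ contains $\Spec R^{\rm ev}_{\infty,0}$.
\medskip

The inertial characters at $Q_N$ make $R^{\rm ev}_{Q_N,0}$ an algebra over $\Lambda=\cO[[\Z_p^{nq}]]$, and the quotient by the augmentation ideal is $R^{\rm ev}_{\emptyset,0}$. By Proposition \ref{prop:lift}, $R^{\rm ev}_{\infty,0}$ is finite over $\Lambda$.

Let $\kappa$ be a character of finite order of $\Z_p^{nq}$, and extend $\cO$ to contain its values. For $N$ large, let $R_{N,\kappa}$ be the fibre of $R^{\rm ev}_{Q_N}$ at $\kappa$. It classifies lifts with fixed inertial characters at $Q_N$. This is a liftable condition, whose tangent space consists of the unramified classes.

We count the relations of weight zero that define $R_{N,\kappa}$ as a quotient of $\cR^{\rm ev}_N$. Passing to the unramified condition at $Q_N$ makes the Selmer group of $\g_0$ smaller and its dual Selmer group larger. The number of relations is at most the sum of these two changes, which is $nq$ by Greenberg-Wiles. The obstructions of non-zero weight are the same as before. So $(R_{N,\kappa})_0$ has dimension at least $1$. It is finite over $\cO$ by Proposition \ref{prop:lift}, so it has a point of characteristic zero, and that point is automorphic.

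By (A) and the choice of $K$, this point occurs in $M_{Q_N}$. So the fibre at $\kappa$ of $M_{Q_N}\otimes_{R^{\rm cr}_{Q_N,0}}R^{\rm ev}_{Q_N,0}$ has positive $\cO$-rank, and the same holds in the limit. The characters $\kappa$ are Zariski dense in $\Spec\Lambda$. Hence the support of $M_\infty$ meets $\Spec R^{\rm ev}_{\infty,0}$ in a set of dimension $1+nq$. By irreducibility, this set is the whole spectrum.

\medskip
$\bullet$ The deformation ring at a generic reducible point.
\medskip

By Proposition \ref{prop:twist}(ii), the rings $R^{\rm min}_\infty$ and $R^{\rm ev}_\infty$ have the same fixed locus, the spectrum of the power series ring over $\cO$ in the variables of weight zero. Its dimension is $2+nq+d_0=2+nq-u$. Let $\eta\in\Spec R^{\rm cr}_{\infty,0}$ be its generic point, which has characteristic zero, and put
$$A=\bigoplus_j\,(R^{\rm cr}_{\infty,j})_\eta .$$
The balanced lifts form a connected component of the crystalline generic fibre, so we can also compute $A$ with $R_\infty^{\rm bal}$.

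The fixed locus of $R^{\rm bal}_\infty$ has dimension at most $2+nq-u$ as well. This is the usual count of generators over the local lifting rings of $\rb$ at $S\setminus\{p\}$. It uses Proposition \ref{prop:twist}(i), and the fact that those rings have dimension $1+n^2$, like the minimal ones (cf. [DHKM]). So $\eta$ is a generic point of that locus. In other words, $\sum_{j>0}A_jA_{-j}$ is an ideal of definition of $A_0$.

The cotangent space at $\eta$ in non-zero weights is not affected by the minimal conditions, which have weight zero. In weight $j$, it is the cokernel of the linear part of the relations $f$. This linear part is a matrix over the fixed locus, and its initial form modulo $\varpi$ is the generic matrix $T_{\g_j}$. Since $d_j\geq0$, it has a non-zero maximal minor, and the cokernel has dimension $d_j$.

So by (\ref{eq:d}), the cotangent space in non-zero weights has a basis given by elements
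$$x_1,x_2\in A_2,\qquad y_1,\dots,y_{u-2}\in A_{-2}.$$
These elements generate $A$ over $A_0$. Indeed, a long enough product of total weight $j$ of homogeneous generators has a subproduct of weight zero, so it lies in $\eta A_j$, and Nakayama's lemma applies. In particular the products $x_ay_b$ generate an ideal of definition of $A_0$.

\medskip
$\bullet$ Conclusion.
\medskip

The algebra $\cA_\infty$ contains $\prod\End(V_i)$. So we can write $(M_\infty)_\eta=\bigoplus_{i=0}^nV_i\otimes M_i$, and the action of $\cA_\infty$ gives associative products $A_j\otimes M_i\to M_{i+j}$. By the first step, $(M_\infty)_\eta$ is non-zero. It is Cohen-Macaulay of dimension
$$(1+nq)-(2+nq-u)=u-1 .$$
This contradicts Lemma \ref{lem:koszul}, with $\alpha=2$ and $\beta=u-2$. \qed

To conclude we need one geometric lift of $\rb\oplus\rb^\vee$. We use the following case of a theorem of Fakhruddin, Khare and Patrikis (cf. [FKP, Theorem 5.2]). Let $G$ be split semisimple with Lie algebra $\g$, let $p$ be large in terms of $G$, and let $\bar r':G_\Q\to G(k)$ be odd. Assume that:

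\medskip\noindent
- $H^1(\Gal(\Q(\bar r',\zeta_p)/\Q),\g(1))=0$;\\
- $\g$ and $\g(1)$ have no non-zero invariants;\\
- no non-zero $\F_p[G_\Q]$-quotient of $\g$ is a subquotient of $\g(1)$;\\
- there are $p$-adic local lifts at the ramified primes, and a regular crystalline lift at $p$.
\medskip

\noindent Then $\bar r'$ has a finitely ramified lift with Zariski dense image, which at $p$ lies on the same component of the crystalline lifting ring as the given local lift.

\begin{teo}\label{teo:main}
Let $n\geq8$ be even, let $p$ be large in terms of $n$, and let $\rb:G_\Q\to\GL_n(\bar\F_p)$ be odd and satisfy (a) and (b). Then there is an odd, finitely ramified representation $r:G_\Q\to\SO_{2n}(\bar\Q_p)$ with Zariski dense image, crystalline and ordinary at $p$ with distinct Hodge-Tate weights, such that if $r$ is automorphic then $\rb$ is modular.

In particular, the Fontaine-Mazur-Langlands conjecture for such representations $r$ implies Serre's conjecture for all such $\rb$.
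\end{teo}

\pf Since $n$ is even, twisting preserves oddness. So by Lemma \ref{lem:twist} we may assume (c) and (d). The group $H^1(\Q,\g_2)$ is infinite and $H^1(G_p,\g_2)$ is finite. So there is a cocycle $\xi$ with non-zero class that vanishes on $G_p$. Put
$$\bar r'=\exp(\xi)\cdot(\rb\oplus\rb^\vee):G_\Q\to\SO_{2n}(k).$$
This representation is odd, and we check the four hypotheses.

A $p$-power of $g_1$ acts trivially through $\bar r'$, and acts on $\g(1)$ by a non-trivial scalar. This gives the first and third hypotheses, and shows that $\g(1)$ has no invariants. The only invariants in the graded pieces of $\g$ are the multiples of $d\lambda$, and the obstruction to lifting $d\lambda$ to an invariant is $\pm2\xi$. So $\g$ has no invariants either. Local lifts away from $p$ exist by [DHKM]. At $p$ we take a balanced lift of weight $h$.

The theorem of [FKP] now gives a lift $r$. It is balanced, because the balanced lifts form a connected component of the crystalline generic fibre. If $r$ is automorphic, Theorem \ref{teo:converse} shows that $\rb$ is modular. \qed

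\section{Final remarks}

\subsection{On small and odd dimensions}

Lemma \ref{lem:koszul} needs at least two variables of each sign. For even $n$ there are $n/2$ of them in all, which explains the bound $n\geq8$. The lemma is false when $\alpha=1$: one can take $A=\cO[x,y_1,\dots,y_\beta]$, localized at the fixed locus, and let the $M_i$ be the graded pieces of $A[1/x]$.

For odd $n$ the difficulty is in section 5. One has to work with $\SO_{2n+1}$ throughout, and then $d_1+d_{-1}=1$. So the hypothesis $e(U)\geq1$ of Proposition \ref{prop:twist}(iii) fails for one of the modules $\g_{\pm1}$.

\subsection{On the remaining hypothesis}

Theorem \ref{teo:converse} uses the automorphy of just one balanced lift, of any weight and any level. The proof only uses its base change to the solvable CM field $E$. So what is missing for an unconditional proof of Serre's conjecture for these $\rb$ is a residual automorphy statement for a unitary group, in a setting where lifts to characteristic zero do exist.

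\section{Bibliography}

\noindent
[Ar] Arthur, J., {\it The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloquium Publications {\bf 61} (2013)
\newline
[ADP] Ash, A., Doud, D., Pollack, D., {\it Galois representations with conjectural connections to arithmetic cohomology}, Duke Math. J. {\bf 112} (2002)
\newline
[AS] Ash, A., Sinnott, W., {\it An analogue of Serre's conjecture for Galois representations and Hecke eigenclasses in the mod $p$ cohomology of $\GL(n,\Z)$}, Duke Math. J. {\bf 105} (2000)
\newline
[BLGGT] Barnet-Lamb, T., Gee, T., Geraghty, D., Taylor, R., {\it Potential automorphy and change of weight}, Ann. of Math. {\bf 179} (2014)
\newline
[BC] Bella\"{\i}che, J., Chenevier, G., {\it The sign of Galois representations attached to automorphic forms for unitary groups}, Compositio Math. {\bf 147} (2011)
\newline
[BG] Bellovin, R., Gee, T., {\it $G$-valued local deformation rings and global lifts}, Algebra Number Theory {\bf 13} (2019)
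\newline
[CG] Calegari, F., Geraghty, D., {\it Modularity lifting beyond the Taylor-Wiles method}, Invent. Math. {\bf 211} (2018)
\newline
[CM] Calegari, F., Mazur, B., {\it Nearly ordinary Galois deformations over arbitrary number fields}, J. Inst. Math. Jussieu {\bf 8} (2009)
\newline
[Ca] Caraiani, A., {\it Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. {\bf 161} (2012)
\newline
[CHT] Clozel, L., Harris, M., Taylor, R., {\it Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES {\bf 108} (2008)
\newline
[DHKM] Dat, J.-F., Helm, D., Kurinczuk, R., Moss, G., {\it Moduli of Langlands parameters}, J. Eur. Math. Soc. {\bf 27} (2025)
\newline
[Di] Dieulefait, L., {\it Remarks on Serre's modularity conjecture}, arXiv:math/0603439
\newline
[DT] Dotto, A., Thorne, J., {\it On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764
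\newline
[EGA] Grothendieck, A., {\it \'El\'ements de g\'eom\'etrie alg\'ebrique IV, seconde partie}, Publ. Math. IH\'ES {\bf 24} (1965)
\newline
[FKP] Fakhruddin, N., Khare, C., Patrikis, S., {\it Lifting and automorphy of reducible mod $p$ Galois representations over global fields}, Invent. Math. {\bf 228} (2022)
\newline
[FC] Faltings, G., Chai, C.-L., {\it Degeneration of abelian varieties}, Springer (1990)
\newline
[Ge] Geraghty, D., {\it Modularity lifting theorems for ordinary Galois representations}, Math. Ann. {\bf 373} (2019)
\newline
[He] Herzig, F., {\it The weight in a Serre-type conjecture for tame $n$-dimensional Galois representations}, Duke Math. J. {\bf 149} (2009)
\newline
[KW] Khare, C., Wintenberger, J.-P., {\it Serre's modularity conjecture (I), (II)}, Invent. Math. {\bf 178} (2009)
\newline
[KS] Kret, A., Shin, S. W., {\it Galois representations for general symplectic groups}, J. Eur. Math. Soc. {\bf 25} (2023)
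\newline
[MR] Mazur, B., Rubin, K., {\it Diophantine stability}, Amer. J. Math. {\bf 140} (2018)
\newline
[Ne] Nekov\'a\v{r}, J., {\it Eichler-Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 51} (2018)
\newline
[Qi] Qian, L., {\it Potential automorphy for $\GL_n$}, Invent. Math. {\bf 231} (2023)
\newline
[Ra] Ramakrishna, R., {\it Deforming Galois representations and the conjectures of Serre and Fontaine-Mazur}, Ann. of Math. {\bf 156} (2002)
\newline
[Sch] Scholze, P., {\it On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. {\bf 182} (2015)
\newline
[Se] Serre, J.-P., {\it Sur les repr\'esentations modulaires de degr\'e $2$ de $\Gal(\bar\Q/\Q)$}, Duke Math. J. {\bf 54} (1987)
\newline
[SW] Skinner, C., Wiles, A., {\it Residually reducible representations and modular forms}, Publ. Math. IH\'ES {\bf 89} (1999)
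\newline
[St] Stanley, R., {\it Linear Diophantine equations and local cohomology}, Invent. Math. {\bf 68} (1982)
\newline
[Ta] Taylor, R., {\it Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations. II}, Publ. Math. IH\'ES {\bf 108} (2008)
\newline
[Th] Thorne, J., {\it Towards the Fontaine-Mazur conjecture for $\GL(2)$}, arXiv:2608.07186
\newline
[VdB] Van den Bergh, M., {\it Cohen-Macaulayness of modules of covariants}, Invent. Math. {\bf 106} (1991)
\newline
[We] Wedhorn, T., {\it Congruence relations on some Shimura varieties}, J. Reine Angew. Math. {\bf 524} (2000)
\newline
[YZ] Yang, X., Zhu, X., {\it On the generic part of the cohomology of Shimura varieties of abelian type}, arXiv:2505.04329
\newline
[Zh] Zhu, X., {\it Coherent sheaves on the stack of Langlands parameters}, arXiv:2008.02998

\end{document}
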